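\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\title{Quantized blowup at infinity from localized data for the critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long time behavior of all global radial solutions of $(-\partial_t^2+\Delta)u+u^5=0$ in $\R^{1+3}$ with compactly supported data. Such a solution either scatters or splits into a free wave and a rescaled ground state $\pm\lambda(t)^{1/2}W(\lambda(t)x)$, where $\lambda(t)\sim\Lambda t^\mu$ and $\mu\in\{0,6,8,10,\dots\}$. Each of these exponents is attained by $C_c^\infty$ data arbitrarily close to the ground state family. Every other exponent $\mu>-1$ is attained by smooth data which decay like $|x|^{-1-\mu/2}$, and this power cannot be improved.
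\end{abstract}

\maketitle

\section{Introduction}

Our subject is the behavior as $t\to\infty$ of radial solutions of
\begin{equation}\label{eq:main}
(-\partial_t^2+\Delta)u+u^5=0,\qquad u:[t_0,\infty)\times\R^3\to\R .
\end{equation}
Let $W(x)=(1+\frac13|x|^2)^{-1/2}$ be the ground state, and write $W_\lambda(x)=\lambda^{1/2}W(\lambda x)$, $u[t]=(u(t),\partial_tu(t))$ and $B_t=\{|x|<t\}$. We say that the data have \emph{decay order $\sigma$} if
\[ |u(t_0,x)|+|x|\,|\nabla_{t,x}u(t_0,x)|\lesssim|x|^{-1-\sigma}\quad\text{for large }|x|. \]
Both of our results involve the set
\[ \mc S:=\{0\}\cup\{6,8,10,\dots\}. \]

\begin{theorem}\label{thm:ex}
Let $\mu>-1$ and $\delta>0$. For some $t_0\ge1$, Eq.~\eqref{eq:main} has a radial $C^\infty$ solution of energy class such that $\eta(t,x):=u(t,x)-t^{\mu/2}W(t^\mu x)$ obeys
\begin{equation}\label{eq:DK}
\|\nabla_{t,x}\eta(t)\|_{L^2(B_t)}+\|\nabla_{t,x}u(t)\|_{L^2(\R^3\setminus B_t)}\le\delta,\qquad t\ge t_0,
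\end{equation}
and $u[t]-(W_{t^\mu},0)-v[t]\to0$ in $\dot H^1\times L^2$ for a free wave $v$. Moreover:
\begin{enumerate}
\item If $\mu\in\mc S$, then $u$ vanishes for $|x|\ge t$. In particular, its data belong to $C_c^\infty$.
\item If $\mu\notin\mc S$, the data have decay order $\mu/2$. For $\delta$ below an absolute constant, no radial solution satisfying \eqref{eq:DK} has data of a higher decay order.
\end{enumerate}
\end{theorem}

The converse requires neither smallness nor smoothness.

\begin{theorem}\label{thm:rig}
Let $u$ be a radial energy class solution on $[t_0,\infty)$ which does not scatter. Then $u[t]=\pm(W_{\lambda(t)},0)+v[t]+o(1)$ in $\dot H^1\times L^2$ with a free wave $v$, and the following holds.
\begin{enumerate}
\item If the data are compactly supported, then $\lambda(t)/t^\mu\to\Lambda$ for some $\mu\in\mc S$ and $\Lambda\in(0,\infty)$.
\item If the data have decay order $\sigma>-\frac12$, then either the conclusion of (1) holds or $\liminf_{t\to\infty}\log\lambda(t)/\log t\ge2\sigma$.
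\end{enumerate}
\end{theorem}

Solutions satisfying \eqref{eq:DK} were discovered by Donninger and Krieger \cite{DK}, for $|\mu|$ small and with energy class regularity. They adapted the finite time construction of Krieger, Schlag and Tataru \cite{KST}. Pillai \cite{Pil} obtained a large class of scales, including oscillating ones, still under a smallness condition on $t\lambda'/\lambda$. It was anticipated in \cite{DK} that the solutions are smooth and that $\mu$ may be taken down to $-1$, so that smoothness does not quantize the rates.

Theorem \ref{thm:ex} provides smooth solutions in the whole range. Our main point, however, is that the rates \emph{are} quantized by spatial localization. The strong soliton resolution conjecture refuted in \cite{DK} fails even for $C_c^\infty$ data. For such data, on the other hand, the soliton cannot spread out, and if it concentrates it does so at least as fast as $t^6$ and never faster than all powers of $t$.

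The classification starts from the radial soliton resolution theorem. It also explains why $\mu>-1$ is the natural range.

\begin{theorem}[Duyckaerts--Kenig--Merle \cite{DKM}]\label{thm:DKM}
For every radial energy class solution on $[t_0,\infty)$ there are a free wave $v$, an integer $J\ge0$, signs $\iota_j$ and scales $t^{-1}\ll\lambda_1(t)\ll\dots\ll\lambda_J(t)$ such that
\[ u[t]-v[t]-\sum_{j=1}^J\iota_j(W_{\lambda_j(t)},0)\to0\quad\text{in }\dot H^1\times L^2 . \]
\end{theorem}

Shen \cite{Shen} recently proved that $J\le1$, which is the first assertion of Theorem \ref{thm:rig}. We borrow from that paper the idea of measuring the radiation by a maximal function, and we include a short proof of $J\le1$ for completeness. Without radial symmetry, a counterexample to resolution into fixed profiles is given in \cite{CHS}.

Several other works are related to ours. The center-stable manifold of $W$ is constructed in \cite{KNS}. Kadar \cite{Kad} constructs smooth finite time blowup with quantized rates; there the discreteness comes from regularity across the backward lightcone. That incoming radiation drives the scale is visible in both \cite{Kad} and \cite{Pil}. For compactly supported data this radiation is the nonlinear late time tail, which for small solutions is studied in \cite{SBCR} and \cite{LX}. A dependence of the rate on the decay of the data is known for the critical heat equation, see \cite{FK} and \cite{PMW}.

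\subsection{A roadmap of the proof}
\begin{enumerate}
\item In Section \ref{sec:in} we show that the soliton reflects $w=|x|u$ like a Neumann boundary. Roughly, an incoming wave $c(t+|x|)^{-k}$ forces $\sqrt{3/\lambda(t)}\sim2ct^{-k}$. We integrate the equation in the radial direction, so no distorted Fourier transform and no smallness of $k$ are needed.
\item In Section \ref{sec:out} we expand $w$ in inverse powers of $t+|x|$. For compactly supported data the series converges, and the powers $1$ and $2$ are absent.
\item In Section \ref{sec:rig} we show that the first coefficient which survives as $t-|x|\to\infty$ determines the rate. If none survives, an iteration with controlled constants collapses the soliton in finite time, which is a contradiction.
\item In Section \ref{sec:ex} we cancel the unwanted coefficients and the unstable mode by a topological shooting argument in the spirit of \cite{CMM}.
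\end{enumerate}

\subsection{Notation}
Put $r=|x|$, $w=ru$, $p=t-r$ and $q=t+r$. We write $w(t,r)$ or $w(p,q)$ according to the names of the arguments. Then $w_t=w_q+w_p$, $w_r=w_q-w_p$ and
\[ w_{tt}-w_{rr}=4w_{pq}=N:=w^5/r^4 . \]
We have $\|u[t]\|_{\dot H^1\times L^2}^2=4\pi\|(w_r,w_t)\|^2_{L^2(0,\infty)}$. For $f(0)=0$ we constantly use the bound $|f(r)|\le r^{1/2}\|f'\|_{L^2(0,r)}$ and Hardy's inequality.

Locally in $r>0$, an energy class solution is the sum of an $H^1$ function of $p$, an $H^1$ function of $q$ and a $C^1$ function. This justifies the traces, flux identities and integrations along characteristics below. The standard local and small data theory is used without comment, see \cite{Sog}.

The static solutions are
\[ Q_a(r)=\frac{ar}{\sqrt{r^2+\ell^2}},\qquad\ell=\frac{a^2}{\sqrt3},\qquad a\in\R . \]
For $a>0$ we have $Q_a=rW_\lambda$ with $\lambda=3/a^2$. The slope $Q_a'(0)$ takes every real value.

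We set $\mc K:=\frac12\mc S=\{0,3,4,5,\dots\}$ and denote the Hardy--Littlewood maximal operator by $M$. Given a small \emph{aperture} $\theta>0$, we write
\[ \rho=\theta t,\qquad\tilde p=(1+\tfrac\theta4)p, \]
and we call $\{\rho/2\le r\le2\rho\}$ \emph{the zone}. Implicit constants are independent of $\theta$ unless this is indicated.

\section{Estimates near the soliton}\label{sec:in}

\subsection{Propagation towards the center}
In this subsection $\rho$ is any fixed radius. For $r\le\rho$ we have
\begin{equation}\label{eq:char}
\begin{aligned}
w_q(t,r)&=w_q(t+r-\rho,\rho)+\tfrac12\int_r^\rho N(t+r-s,s)\,ds,\\
w_p(t,r)&=w_p(t-r+\rho,\rho)-\tfrac12\int_r^\rho N(t-r+s,s)\,ds .
\end{aligned}
\end{equation}
Let $w$ be a solution on $[t-\rho,t+\rho]$. We call $0\le g\in L^2(\R)$ a \emph{flux bound} at $(t,\rho)$ if
\[ g(s)\ge|w_q(s-\rho,\rho)|\ \text{ on }[t,t+2\rho],\qquad g(s)\ge|w_p(s+\rho,\rho)|\ \text{ on }[t-2\rho,t]. \]

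\begin{lemma}\label{lem:side}
Suppose $\|w_r(t)\|_{L^2(0,\rho)}\le K$, and let $g$ be a flux bound with $\|g\|_{L^2}$ small in terms of $K$. Set $f(r):=w_r(t,r)-\int_r^\rho N(t,s)\,ds$. Then, with constants depending on $K$,
\[ \|(f,w_t(t))\|_{L^2(0,\rho)}\lesssim\|g\|_{L^2},\qquad\int_0^r(|f|+|w_t(t)|)\lesssim r\,Mg(t)\quad(r\le\rho). \]
\end{lemma}

\begin{proof}
By the symmetries we may take $t=0$ and $\rho=1$. Define
\[ g^*(r)=\sup_{s\ge r}\frac1s\int_{-2s}^{2s}g,\quad n(r)=\frac1r\int_{-r}^r|w_t(t',r)|\,dt',\quad B(r)=\sup_{|t'|\le r}|w(t',r)|, \]
and $I(r)=\int_r^1B^4s^{-3}ds$. We have $g^*(r)\lesssim\min\{Mg(0),Mg(r),r^{-1/2}\|g\|_{L^2}\}$. Hence $\|g^*\|_{L^2}\lesssim\|g\|_{L^2}$ and $\int s\,g^*(s)^4ds\lesssim\|g\|_{L^2}^4$.

The oscillation of $N(\cdot,s)$ on $[-s,s]$ is at most $5B(s)^4s^{-3}n(s)$. Adding the two identities \eqref{eq:char} therefore gives, for $|t'|\le r$,
\begin{equation}\label{eq:wt}
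|w_t(t',r)|\le g(t'+r)+g(t'-r)+\tfrac52\int_r^1B^4s^{-3}n\,ds .
\end{equation}
Thus $n(r)\le g^*(r)+5\int_r^1B^4s^{-3}n\,ds$. Since $g^*$ is nonincreasing, Gronwall's inequality yields $n\le g^*e^{5I}$.

From $B(r)\le|w(0,r)|+rn(r)$ we now get $I(r)\le32K^4+C\|g\|_{L^2}^4e^{20I(r)}$. By continuity, $I\le32K^4+1$ on $(0,1]$. So \eqref{eq:wt} gives $|w_t(0,r)|\lesssim g(r)+g(-r)+g^*(r)$. Subtracting the two identities \eqref{eq:char} gives the same bound for $f$, and both claims follow.
\end{proof}

\begin{lemma}\label{lem:ode}
In the setting of Lemma \ref{lem:side}, assume $Mg(t)<\infty$. For $a\in\R$ put $\eps=w(t)-Q_a$ and $V=r^{-4}\sum_{i=0}^4w^iQ_a^{4-i}$. Let $\varphi$ solve $\varphi''+V\varphi=0$, $\varphi(0)=0$, $\varphi'(0)=1$. Then on $[0,\rho]$
\[ \eps=\int_0^rf+\kappa\varphi+z,\qquad z(0)=0,\quad|z'|\lesssim Mg(t),\qquad\kappa=\int_0^\rho N(t,r)\,dr-Q_a'(0). \]
\end{lemma}

\begin{proof}
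The function $\tilde\eps=\eps-\int_0^rf$ solves $\tilde\eps''+V\tilde\eps=-V\int_0^rf$, and $\int_0^\rho r|V|\,dr\lesssim1$. Volterra iteration from $r=0$ produces $\varphi$. It also produces a particular solution $z$ with $z(0)=z'(0)=0$ and $|z'|\lesssim Mg(t)$.

A second homogeneous solution near $0$ is $\varphi\int_r^{r_0}\varphi^{-2}$, which tends to $1$ as $r\to0$. Since $\tilde\eps(0)=0$, the difference $\tilde\eps-z$ is a multiple of $\varphi$. The factor is $\tilde\eps'(0)=\kappa$.
\end{proof}

\subsection{Modulation}
Let $\mc L=-\partial_x^2-15(1+x^2)^{-2}$ on $(0,\infty)$, with the Dirichlet condition. For $a>0$,
\[ \phi:=\partial_aQ_a=\Phi(r/\ell),\qquad\Phi(x)=\frac{x(x^2-1)}{(1+x^2)^{3/2}},\qquad\mc L\Phi=0 . \]
As $\Phi$ has one positive zero, $\mc L$ has a single negative eigenvalue $-\gamma^2$, where $\gamma>0$. Its eigenfunction $\psi>0$ decays exponentially. Fix $0\le\zeta\in C_c^\infty(2,3)$ with $\int\zeta\psi=1$, and note that $\int\zeta\Phi>0$. The potential is a compact perturbation in $\dot H^1$. Hence, if $f(0)=0$ and $\int f\zeta=0$, we have the standard bounds
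\begin{equation}\label{eq:coer}
\|f'\|_{L^2}\lesssim\|\mc Lf\|_{\dot H^{-1}},\qquad\|f'\|_{L^2}^2\lesssim\langle\mc Lf,f\rangle+C\langle f,\psi\rangle^2 .
\end{equation}

From now on $\rho=\theta t$ and $w^\flat(t,r):=w(t,\min\{r,\rho\})$. We fix a small absolute constant $d_0$.

\begin{definition}
A solution \emph{carries a bubble} of aperture $\theta$ on a time interval if there is a positive $C^1$ function $a(t)$ such that, with $\eps=w-Q_a$,
\begin{equation}\label{eq:orth}
\int\eps\,\zeta(r/\ell)\,dr=0,\qquad d(t):=\Big(\|w^\flat_r-Q_a'\|_{L^2(0,\infty)}^2+\|w_t\|_{L^2(0,\rho)}^2\Big)^{1/2}\le d_0 .
\end{equation}
\end{definition}

The implicit function theorem provides a locally unique such $a$ whenever the solution is close enough to the family $(Q_a,0)$. The region $r>\rho$ shows that $(\ell/\rho)^{5/2}\lesssim d$. We also use
\[ m(t):=\sup_{0<r\le\rho}\frac{|\eps(t,r)|+\int_0^r|w_t|}{\sqrt{r(r+\ell)}} . \]
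Differentiating the orthogonality condition gives $|a'|\lesssim\ell^{-1}\int_0^{3\ell}|w_t|$. With the Cauchy--Schwarz inequality we obtain
\begin{equation}\label{eq:m}
|a'|\lesssim m\lesssim d/a .
\end{equation}

\begin{lemma}\label{lem:obs}
If $w$ carries a bubble and $g$ is a small flux bound at $(t,\rho)$, then
\[ d(t)\lesssim\|g\|_{L^2}+\rho^{-5/2}|w(t,\rho)|^5,\qquad m(t)\lesssim Mg(t). \]
\end{lemma}

\begin{proof}
By the definition of $f$,
\[ w^\flat_{rr}+(w^\flat)^5r^{-4}=(1_{r<\rho}f)'+1_{r>\rho}\,w(t,\rho)^5r^{-4}. \]
Subtract the equation of $Q_a$. The terms which are nonlinear in $w^\flat-Q_a$ are $O(d^2)$ in $\dot H^{-1}$. So \eqref{eq:coer} and Lemma \ref{lem:side} give the first bound.

For the second we use Lemma \ref{lem:ode}. Since $\int_0^\rho r|V-5Q_a^4r^{-4}|\,dr\lesssim d$, we have $|\varphi+\ell\phi|\lesssim d\cdot r$. Hence $|\int\varphi\,\zeta(r/\ell)\,dr|\simeq\ell^2$, and \eqref{eq:orth} forces $|\kappa|\lesssim Mg(t)$. Thus $|\eps|\lesssim rMg(t)$, and Lemma \ref{lem:side} bounds the remaining term in $m$.
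\end{proof}

\subsection{The reflection law}
We correct the modulation parameter by the momentum along the resonance. Such corrections are common in modulation theory, see e.g.\ \cite{JL}. Set
\[ b(t):=(\phi w)(t,\rho)+\int_0^\rho\phi\,w_t\,dr,\qquad\alpha:=a\rho^{-1/2}+d . \]

\begin{lemma}\label{lem:b}
If $w$ carries a bubble, then
\begin{gather}
|b-a|+|w(t,\rho)-a|\lesssim\rho^{1/2}d,\label{eq:ba}\\
|b'-2(1+\theta)w_q(t,\rho)|\lesssim\alpha^4|w_q(t,\rho)|+\rho^{-1/2}\alpha^5+\rho^{1/2}\alpha m^2 .\label{eq:b}
\end{gather}
\end{lemma}

\begin{proof}
At $r=\rho$ we have $|\phi-1|+\rho|\phi_r|\lesssim(\ell/\rho)^2\lesssim\alpha^4$ and $|Q_a-a|+\rho Q_a'\lesssim\rho^{1/2}(\ell/\rho)^{5/2}$. This gives \eqref{eq:ba}.

Next insert $w_{tt}=\eps_{rr}+(w^5-Q_a^5)r^{-4}$, integrate by parts twice, and use $\phi_{rr}=-5Q_a^4r^{-4}\phi$. The result is
\begin{align*}
b'={}&\big[2(1+\theta)\phi w_q-\phi Q_a'-\phi_r\eps+(\phi_t+\theta\phi_r)w\big]_{r=\rho}\\
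&+\int_0^\rho\phi_tw_t\,dr+\int_0^\rho\phi\,\frac{w^5-Q_a^5-5Q_a^4\eps}{r^4}\,dr .
\end{align*}
We have $Q_a+|\eps|\lesssim\rho^{1/2}\alpha$ on $[0,\rho]$, and $|\phi_t|\lesssim a^{-1}m\min\{1,\ell^2/r^2\}$ by \eqref{eq:m}. So the boundary terms after the first are $O(\rho^{-1/2}\alpha^5+\alpha^4m)$, and $\alpha^4m\le\rho^{-1/2}\alpha^7+\rho^{1/2}\alpha m^2$.

A dyadic decomposition bounds the first integral by $Ca^{-1}\ell m^2\lesssim am^2$. Finally $|\phi|\eps^2\lesssim r^2m^2$, so by Hardy's inequality the last integral is at most
\[ Cm^2\int_0^\rho(Q_a+|\eps|)^3r^{-2}dr\lesssim\rho^{1/2}\alpha m^2.\qedhere \]
\end{proof}

\subsection{Control of the outgoing wave}
Let $E(f)=\int_0^\infty(\frac12f'^2-\frac16f^6r^{-4})\,dr$, and define the excess energy
\[ \mc E(t):=E(w^\flat(t))+\tfrac12\int_0^\rho w_t^2\,dr-E(Q_1). \]
Since $Q_a$ is a critical point of $E$, we have $|\mc E|\lesssim d^2$. It will be essential that all constants in the next result are absolute.

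\begin{proposition}\label{prop:flux}
There is $\theta_0\in(0,\frac1{100})$ with the following property. Let $w$ carry a bubble on an interval $I$ starting at $T$. Let $\nu>0$ be locally Lipschitz with $\theta(1+t|\nu'|/\nu)\le\theta_0$ and $d(T)\le\nu(T)$. Suppose that for some $F\in H^1_{\rm loc}$,
\begin{equation}\label{eq:Z}
|w_q|+|w_p-F'(p)|+|w|^5r^{-3}\le\rho^{-1/2}\nu(t)\quad\text{in the zone, for }t\in I .
\end{equation}
Then, on $I$, we have $\mc E\le C\nu^2$ and
\begin{equation}\label{eq:Ep}
\tfrac12F'(t-\rho)^2-C\nu^2/\rho\le-\mc E'\le2F'(t-\rho)^2+C\nu^2/\rho .
\end{equation}
If $I=[T,\infty)$, then in addition
\begin{equation}\label{eq:dF}
d(t)+\|F'\|_{L^2(t-2\rho,t)}\lesssim\nu(t),\qquad t\ge e^{3\theta}T .
\end{equation}
If moreover $\nu\to0$, then $\int_t^{2t}m^2\lesssim_\theta\nu(t)^2$ for large $t$.
\end{proposition}

\begin{proof}
The energy identity reads
\[ \mc E'=\Big[(1+\theta)w_q^2-(1-\theta)w_p^2-\frac{w^5}{3\rho^3}\big((1+\theta)w_q+(1-\theta)w_p\big)\Big]_{r=\rho}, \]
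and \eqref{eq:Ep} follows from \eqref{eq:Z}. Put $t_\pm=e^{\pm3\theta}t$, assume $[t_-,t_+]\subset I$, and set
\[ \Gamma=\nu(t)^2+\int_{(1-\theta)t_-}^{(1-\theta)t_+}F'^2 . \]
The interval of integration contains $[t-2\rho,t]$. By \eqref{eq:Z},
\begin{equation}\label{eq:g}
g=|F'|1_{[t-2\rho,t]}+C\rho^{-1/2}\nu(t)1_{[t-2\rho,t+2\rho]}
\end{equation}
is a flux bound at $(t,\rho)$. If $\Gamma$ is small, Lemma \ref{lem:obs} gives $d(t)^2\lesssim\Gamma$. Otherwise this bound is trivial. Together with \eqref{eq:Ep} we infer
\begin{equation}\label{eq:Gam}
|\mc E(t_-)|+|\mc E(t_+)|\lesssim\Gamma\lesssim\mc E(t_-)-\mc E(t_+)+C\nu(t)^2 .
\end{equation}
Hence there is an absolute $\vartheta\in(0,1)$ such that
\[ \mc E(t_+)\le\vartheta\mc E(t_-)+C\nu(t)^2,\qquad-\mc E(t_-)\le-\vartheta\mc E(t_+)+C\nu(t)^2 . \]
On $[t_-,t_+]$ the function $\nu^2$ changes by a factor of at most $e^{12\theta_0}$. We choose $\theta_0$ so that $\vartheta e^{12\theta_0}<1$.

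Iterating the first inequality from $T$ gives $\mc E\le C\nu^2$ at the times $e^{6n\theta}T$, and \eqref{eq:Ep} fills the gaps. If $I$ is unbounded, we iterate the second inequality towards infinity, where $\mc E$ is bounded, and obtain $\mc E\ge-C\nu^2$. Then \eqref{eq:Gam} gives $\Gamma\lesssim\nu^2$, which implies \eqref{eq:dF}. The last claim follows from $m\lesssim Mg$, \eqref{eq:g}, \eqref{eq:dF} and the $L^2$ boundedness of $M$.
\end{proof}

\begin{corollary}\label{cor:rate}
Let $k>-\frac12$, $k\ne0$ and $c\neq0$. Suppose that for every small $\theta$ the solution carries a bubble for large $t$, with the same function $a$, and that in the zone
\[ w_q=-kcq^{-k-1}+o(t^{-k-1}),\qquad|w_p-F'(p)|+|w|^5r^{-3}=o(t^{-k-1}). \]
If $k>0$, suppose also that $w(t,\rho)\to0$. Then $t^ka(t)\to2c$.
\end{corollary}

\begin{proof}
Proposition \ref{prop:flux} applies from a large time on, with $\nu=C\theta^{1/2}t^{-k-1/2}+C_\theta t^{-k-1}$. By \eqref{eq:ba},
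\[ \rho^{-1/2}\alpha^5\lesssim|w(t,\rho)|^5\rho^{-3}+\rho^{-1/2}d^5=o(t^{-k-1}). \]
So the integral over $[t,2t]$ of the right-hand side of \eqref{eq:b} is $o(t^{-k})$. We integrate \eqref{eq:b} from a fixed time if $k<0$. If $k>0$ we integrate from infinity, where $b\to0$ by \eqref{eq:ba}. In both cases $t^kb\to2c(1+\theta)^{-k}$. Now \eqref{eq:ba} gives $\limsup|t^ka-2c|\lesssim\theta$, and $\theta$ is arbitrary.
\end{proof}

\section{Expansion at null infinity}\label{sec:out}

A solution with $|w|\lesssim q^{1/2}$ on a rectangle $[0,p_1]\times[q_1,\infty)$, $q_1>p_1$, satisfies
\begin{equation}\label{eq:V}
w(p,q)=F(p)+G(q)-4\int_0^p\int_q^\infty\frac{w(p',q')^5}{(q'-p')^4}\,dq'dp' .
\end{equation}
Here $F(0)+G(q)=w(0,q)$ and $F(p)-F(0)=\lim_{q\to\infty}(w(p,q)-w(0,q))$. The difference of two such solutions with the same $F$ and $G$ is bounded, and it vanishes by Gronwall's inequality in $p$.

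\subsection{The series solution}
Let $F$ be continuous, and let $G^c=\sum_{j\ge3}G_jq^{-j}$ be a finite sum. We seek a solution of \eqref{eq:V} with $G=G^c$ in the form
\[ F(p)+h(p,q),\qquad h=\sum_{j\ge3}h_j(p)q^{-j}. \]
With $h_0=F$ and $h_1=h_2=0$, this amounts to the triangular system
\begin{equation}\label{eq:rec}
h_j(0)=G_j,\qquad h_j'=-\frac4j\sum_{n+i_1+\dots+i_5=j-3}\binom{n+3}3p^nh_{i_1}\cdots h_{i_5},\qquad j\ge3 .
\end{equation}
Define the majorants $H(p,q)=\sum_{j\ge3}|h_j(p)|q^{-j}$ and $X=|F|+H$. Let $\Omega$ be the set of $(p,q)$ with $0\le p<q$ and $\sup_{s\le p}H(s,q)<\infty$. On $\Omega$, the function $F+h$ solves \eqref{eq:V}. A bound on $H(p,q)$ or $X(p,q)$ always includes the assertion that $(p,q)\in\Omega$.

Taking absolute values in \eqref{eq:rec} gives
\begin{equation}\label{eq:maj}
\sum_{j\ge3}|h_j'(p)|q^{-j}\le4\int_q^\infty\frac{X(p,q')^5}{(q'-p)^4}\,dq'\le\frac43\,\frac{X(p,q)^5}{(q-p)^3}.
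\end{equation}
By convexity we also have, for $q'<q$,
\begin{equation}\label{eq:dq}
jq^{-j-1}\le q'^{-j}/(q-q').
\end{equation}
This controls the $q$-derivative of any such series by its majorant.

\begin{lemma}\label{lem:gour}
Let $0\le p'\le p$ and $x>0$. If $H(p',q)\le x$, $|F|\le x$ on $[p',p]$ and $q-p\ge20x^2$, then
\[ X(p,q)\le3x,\qquad H(p,q)\le H(p',q)+162\,x^5(q-p)^{-2}. \]
\end{lemma}

\begin{proof}
The bound \eqref{eq:maj} remains true if all sums are truncated at $j\le n$. As long as the truncated $X$ is at most $3x$, the truncated $H$ grows by at most $162x^5(q-p)^{-2}<x$. We conclude by continuity and let $n\to\infty$.
\end{proof}

\begin{lemma}\label{lem:comp}
Fix $\theta$ and $\sigma>-\frac12$. Let $G=G^c+G^r$ with $|G^r|+q|\partial_qG^r|\lesssim q^{-\sigma}$. Let $|F|\le A$ on $[0,P]$, where $P\le\infty$ and $A\ge1$ is nondecreasing with $A(p)=o(p^{1/2})$. For large $q_0$, Eq.~\eqref{eq:V} has a solution $w=F+h+G^r+R$ on
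\[ U=\{q\ge q_0,\ 0\le p\le P,\ \tilde p\le q\}, \]
and there
\[ H+q|h_p|+q|h_q|\lesssim_\theta A(p)^5q^{-2},\qquad|R|+q|R_p|+q|R_q|=o(q^{-\sigma}). \]
These bounds and $q_0$ depend on $F$ only through $A$, and $R=0$ if $G^r=0$. If $G^c=0$ and $F(0)=0$, the set $\{q\ge q_0,\,-q\le p\le0\}$ may be added to $U$, with $F=h=0$ there. The solution is smooth if $F$ and $G$ are.
\end{lemma}

\begin{proof}
On $U$ we have $q-p\gtrsim\theta q\gg A(q)^2$. The bounds for $h$ follow from Lemma \ref{lem:gour} with $p'=0$ and $x=A(p)$, from \eqref{eq:maj}, and from \eqref{eq:dq} with $q'=\frac12(p+q)$.

The function $z=G^r+R$ has to solve
\[ z=G^r-4\int_0^p\int_q^\infty\frac{(F+h+z)^5-(F+h)^5}{(q'-p')^4}\,dq'dp' . \]
If $|z|\lesssim q^{-\sigma}$, then $|F+h|+|z|=o(q^{1/2})$ and the integrand is $o(q'^{-2-\sigma})$. For the same reason the right-hand side is a contraction in the norm $\sup q^\sigma|z|$. Since $|p|\le q$, the bounds for $R$ and its derivatives follow. Smoothness is obtained by differentiating \eqref{eq:V} repeatedly, as all $\partial_p^nw$ are $O(q^{1/2})$ locally uniformly in $p$.
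\end{proof}

\subsection{Data of finite decay order}

\begin{lemma}\label{lem:data}
Let $u$ be a global solution whose data have decay order $\sigma>-\frac12$, $\sigma\notin\mathbb Z$. After a time translation,
\[ w(0,q)=\sum_{j\in\mc K,\ j<\sigma}G_jq^{-j}+G^r(q),\qquad|G^r|+q|\partial_qG^r|\lesssim q^{-\sigma}. \]
\end{lemma}

\begin{proof}
Translate time so that $t_0$ is large. In $\{p\le0,\,t\ge t_0\}$ use the coordinates $x=t_0-p$ and $y=q-t_0$, so that $t_0\le x\le y$. By d'Alembert's formula,
\[ w=f_1(x)+f_2(y)+4\iint_{x\le x'\le y'\le y}\frac{w^5}{(x'+y')^4}\,dx'dy',\qquad|f_i(s)|+s|f_i'(s)|\lesssim s^{-\sigma}. \]
If $|w|\lesssim x^{-\sigma}+y^{-\sigma}$, the integral obeys the same bound with a gain of $t_0^{-2-4\sigma}$. So this bound holds by continuity. Moreover,
\begin{equation}\label{eq:wq}
w_q=f_2'(y)+4\int_x^y\frac{w^5}{(x'+y)^4}\,dx' .
\end{equation}
If $\sigma<3$, we use $x^{-5\sigma}\le x^{2-\sigma}$ to get $w_q=O(q^{-\sigma-1})$, and the claim follows.

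For $\sigma>3$, consider the statement
\[ w=\sum_{j\in\mc K,\ j<\beta}O(x^{j-\sigma})q^{-j}+O(x^{\beta-\sigma}q^{-\beta}), \]
in which the coefficients in the sum depend only on $x$. It holds for $\beta=0$. Assume it for some $\beta<\sigma$, insert it into \eqref{eq:wq}, and expand $(q-p')^{-4}$ in $|p'|/q\le x'/q\le1$. Extending the integrals of the coefficients from $[x,y]$ to $[x,\infty)$ costs $O(q^{-3-5\sigma})$. Thus
\[ w_q=\sum_{0\le j<\beta}O(x^{j+1-5\sigma})q^{-j-4}+O(x^{\beta+1-5\sigma}q^{-\beta-4}+q^{-\sigma-1}). \]
Integration from $q=\infty$ gives the statement for $\min\{\beta+3,\sigma\}$, together with its $q$-derivative. After finitely many steps we reach $\beta=\sigma$, and we set $p=0$.
\end{proof}

\subsection{Doubling the decay}
For $\beta\ge2$ and $T\ge1$, let $\mc P(\beta,T)$ be the statement
\[ X\big(p,(1+\tfrac1\beta)p\big)\le(T/p)^\beta\quad\text{for all }p\ge T . \]
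We fix a large absolute constant $L$.

\begin{lemma}\label{lem:double}
Assume $\mc P(\beta,T)$ and $\theta\le\frac1{10\beta}$, and put $T_1=(L/\theta)^{1/\beta}T$. Then the limits $c_j=\lim_{p\to\infty}h_j(p)$ exist for $3\le j<2\beta$. For $p\ge T_1$ we have
\begin{gather}
X(p,\tilde p)\le9(T/p)^\beta\le9\theta/L,\label{eq:X}\\
\sum_{3\le j<2\beta}|h_j(p)-c_j|\tilde p^{-j}+\sum_{j\ge2\beta}|h_j(p)|\tilde p^{-j}\lesssim(T_1/p)^{2\beta}.\label{eq:split}
\end{gather}
In the zone, for $t\ge e^{3\theta}T_1$,
\begin{equation}\label{eq:zone}
\Big|h_q+\sum_{3\le j<2\beta}jc_jq^{-j-1}\Big|+|h_p|+X^5r^{-3}\lesssim\rho^{-1}(T_1/t)^{2\beta}.
\end{equation}
All implicit constants are absolute.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:gour} with $q=\tilde p$, $p'=\tilde p/(1+\frac1\beta)\ge e^{-1/\beta}p\ge T$ and $x=e(T/p)^\beta$. This is allowed, since $x\le e\theta/L$ and $\tilde p-p\ge\theta/4$. It gives \eqref{eq:X}.

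For $s\ge T_1$ we have $(T/s)^{3\beta}\le\theta^3$, so \eqref{eq:maj} yields
\[ \sum_{j\ge3}|h_j'(s)|\tilde s^{-j}\lesssim(\theta s)^{-3}(T/s)^{5\beta}\le s^{-3}(T/s)^{2\beta}. \]
We integrate $h_j'$ over $[p,\infty)$ if $j<2\beta$, and over $[T_1,p]$ if $j\ge2\beta$. In both cases $\tilde p^{-j}\le(s/p)^{2\beta}\tilde s^{-j}$ on the interval of integration. The initial values at $T_1$ contribute at most $(T_1/p)^{2\beta}X(T_1,\tilde T_1)$. This proves \eqref{eq:split}.

In the zone we have $p\ge T_1$, $q-\tilde p\ge\frac34\rho$ and $(t/p)^{2\beta}\lesssim1$. Hence \eqref{eq:zone} follows from \eqref{eq:maj} and \eqref{eq:dq}.
\end{proof}

\section{Quantization of the rates}\label{sec:rig}

This section contains the proof of Theorem \ref{thm:rig}.

\subsection{Reduction to one soliton}
We apply Theorem \ref{thm:DKM}, where $J\ge1$ by assumption. Recall that the energy of a free wave in $r\le t/2$ tends to zero.

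Let $\tau\to\infty$ and, in this paragraph only, $\rho=\tau/20$. For $|t-\tau|\le2\rho$ we have $|w|=o(\rho^{1/2})$ on $[\rho,5\rho]$ and $\|(w_r,w_t)\|_{L^2(\rho,5\rho)}=o(1)$. By integration along characteristics, $w_p(\cdot,\rho)$ and $w_q(\cdot,\rho)$ are $o(1)$ in $L^2(\tau-2\rho,\tau+2\rho)$. So a single $g$ with $\|g\|_{L^2}=o(1)$ is a flux bound for all $|t-\tau|\le\rho$. At one of these times, $Mg(t)=o(\rho^{-1/2})$. In Lemma \ref{lem:ode} choose $a$ such that $\kappa=0$. Then $\|w_r(t)-Q_a'\|_{L^2(0,\rho)}=o(1)$. Since $\|w_r(t)\|^2_{L^2(0,\rho)}\to J\|Q_1'\|_{L^2}^2$, we get $J=1$.

After a change of sign, modulation gives a positive $C^1$ function $a(t)$ which satisfies the orthogonality condition and
\begin{equation}\label{eq:close}
\|(w_r-Q_a',w_t)\|_{L^2(0,t/2)}\to0,\qquad\ell/t\to0,\qquad\lambda\sim3/a^2 .
\end{equation}
In particular, for each $\theta$ the solution eventually carries a bubble.

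For compactly supported data we translate time so that $t_0\ge1$ and $w=0$ for $p\le0$. Then $G=0$, and $w=F+h$ on $\Omega\cap\{q\ge2t_0\}$. In this case we write $\sigma=\infty$ and $t^{-\sigma}=0$.

In case (2) we lower $\sigma$ slightly so that $\sigma\notin\mathbb Z$, and apply Lemma \ref{lem:data}, absorbing $G_0$ into $F$. It suffices to show that either $a\lesssim t^{-\sigma}$, or $t^ka$ has a positive limit for some $k\in\mc K$.

\subsection{The first decay estimate}
By \eqref{eq:V}, $w_p-F'\to0$ as $q\to\infty$, locally uniformly in $p$. As the energy norm is bounded, $F'\in L^2(0,\infty)$, and hence $F=o(p^{1/2})$. Put
\[ A(t)=1+\sup_{p\le t}|F(p)|,\qquad\omega(t)=\sup_{s\ge t}s^{-1/2}A(s). \]
Then $\omega$ decreases to $0$ and $t^{1/2}\omega$ is nondecreasing, so $t|\omega'|\le\frac12\omega$. By Lemma \ref{lem:comp} and uniqueness, for each fixed $\theta$ and large $t$,
\begin{equation}\label{eq:diff}
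|w-F-h|+t|\nabla_{p,q}(w-F-h)|\lesssim_\theta t^{-\sigma}\quad\text{in the zone}.
\end{equation}

Fix a small $\theta$; in this subsection constants may depend on it. By Lemma \ref{lem:comp}, Proposition \ref{prop:flux} applies with $\nu=C(\omega^5+t^{-\sigma-1/2})$. It gives $\int_t^{2t}|F'|\lesssim t^{1/2}\nu(t)$, and therefore
\[ \omega(2t)\le\big(2^{-1/2}+C\omega(t)^4\big)\omega(t)+Ct^{-\sigma-1/2}. \]
This shows first that $\omega$ decays like a power, so that $\sum_n\omega(2^n)^4<\infty$. A second iteration then gives $t^{1/2}\omega(t)\lesssim1+t^{-\sigma}$.

If $\sigma<0$, then \eqref{eq:ba} and \eqref{eq:dF} yield $a\lesssim t^{-\sigma}$, and we are done. If $\sigma>0$, then $F$ is bounded and $t^{1/2}\nu\lesssim t^{-2}+t^{-\sigma}$. Hence $F$ has a limit $c_0$, and
\[ |F(t)-c_0|+|a(t)-c_0|\lesssim t^{-2}+t^{-\sigma}. \]
If $c_0\ne0$ we have the case $\mu=0$. If $c_0=0$ and $\sigma<2$ we are done as well. In the remaining case $X(p,\frac32p)\lesssim p^{-2}$, so $\mc P(2,T)$ holds for all large $T$.

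\subsection{The first surviving coefficient}
Suppose that $\mc P(\beta,T)$ holds for some $\beta<\sigma$, and let $\beta'=\min\{2\beta,\sigma\}$.

Assume first that $c_k\ne0$ for some $3\le k<\beta'$, and take the least such $k$. By \eqref{eq:X}, \eqref{eq:zone} and \eqref{eq:diff}, Corollary \ref{cor:rate} applies. Thus $t^ka\to2c_k$. Necessarily $c_k>0$, and
\[ \lambda(t)\sim\tfrac34c_k^{-2}\,t^{2k},\qquad2k\in\mc S . \]

Assume next that all these $c_j$ vanish and that $\sigma<\infty$. For a fixed small $\theta$, Proposition \ref{prop:flux} then applies with $\nu=Ct^{-\beta'-1/2}$. Since $F\to0$, we obtain from \eqref{eq:dF}, \eqref{eq:split} and \eqref{eq:ba} that
\[ X(p,\tilde p)=O(p^{-\beta'}),\qquad a=O(t^{-\beta'}). \]
If $\beta'=\sigma$ we are done. Otherwise $\mc P(2\beta,T')$ holds for some $T'$, and we repeat the argument. The process ends after finitely many steps, which proves part (2).

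\subsection{Exclusion of faster concentration}
Let the data be compactly supported. Starting from $\beta=2$, we repeat the last step while keeping track of $T$. We take the initial $T\ge2t_0$ so large that the norm in \eqref{eq:close} is at most $1/L$ for $t\ge T$.

Assume $\mc P(\beta,T)$ and $c_j=0$ for all $3\le j<2\beta$. Set
\[ \theta=\frac{\theta_0}{4\beta},\qquad T_1=(L/\theta)^{1/\beta}T,\qquad T_2=e^{3\theta}T_1 . \]
For $t\ge T_2$, \eqref{eq:X} and \eqref{eq:close} give
\[ 3^{1/4}(\rho/\ell+\ell/\rho)^{-1/2}=\rho^{-1/2}Q_a(\rho)\le10/L . \]
So $\ell/\rho$ is either very small or very large. It is continuous and tends to zero, hence
\begin{equation}\label{eq:ell}
\ell(t)\lesssim L^{-2}\theta t\quad\text{for all }t\ge T_2 .
\end{equation}
In particular, $w$ carries a bubble of aperture $\theta$ on all of $[T_2,\infty)$.

By \eqref{eq:zone}, Proposition \ref{prop:flux} applies on this interval with
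\[ \nu(t)=C(T_1/\rho)^{1/2}(T_1/t)^{2\beta}, \]
where $C$ is absolute. The factor $T_1^{1/2}$ ensures that $\nu(T_2)\ge d_0$. From \eqref{eq:dF} we get
\[ \int_{t-2\rho}^t|F'|\lesssim T_1^{1/2}(T_1/t)^{2\beta},\qquad t\ge e^{6\theta}T_1 . \]
We sum this over $t=(1-2\theta)^{-n}p$, $n\ge1$. The series is geometric with ratio $(1-2\theta)^{2\beta}\le e^{-\theta_0}$. Together with $F\to0$ and \eqref{eq:split}, this gives
\[ X(p,\tilde p)\le CT_1^{1/2}(T_1/p)^{2\beta},\qquad p\ge e^{6\theta}T_1, \]
with an absolute $C\ge e$. Hence $\mc P(2\beta,T')$ holds with $T'=(CT_1^{1/2})^{1/(2\beta)}T_1\ge T_2$, and
\[ \log T'\le\Big(1+\frac1{4\beta}\Big)\log T+\frac{C\log\beta}\beta . \]

Suppose that we never meet a nonzero $c_k$. Then this step can be performed for all $\beta=2^n$, and the last inequality shows that the times $T$ stay bounded. Fix $t$ larger than all of them and let $\theta\to0$ in \eqref{eq:ell}. We find $\ell(t)=0$, which contradicts $a(t)>0$. So some $c_k$ is nonzero, and Theorem \ref{thm:rig} is proved.\qed

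\begin{remark}
For compactly supported data with $c_0=0$, Eq.~\eqref{eq:rec} gives $c_3=-\frac43\int_0^\infty F^5$. Thus $\mu=6$ exactly when this integral is nonzero, and then $\Lambda=\frac{27}{64}\big(\int_0^\infty F^5\big)^{-2}$.
\end{remark}

\section{Construction of the solutions}\label{sec:ex}

Let $k=\mu/2>-\frac12$ and $\mc J=\{j\in\mathbb Z:3\le j<k\}$. We choose, in this order, a small $\delta_1\ll\delta$, a number $c>0$, a small $\theta$ and a large initial time $T$. Constants may depend on $k$, $\delta_1$ and $c$. Until the last subsection, $o(1)$ refers to $T\to\infty$. We always take $G^c=0$.

\subsection{Choice of the radiation}

\begin{lemma}\label{lem:mom}
There are $c>0$ and a continuous family $F_\xi\in C_c^\infty(0,1)$, defined for $\xi\in\R^{\mc J}$ near $0$, with $\|F_\xi'\|_{L^2}\le\delta_1$ and the following property. For $F=F_\xi$ we have $h_j(1)=\xi_j$ for $j\in\mc J$, and $h_k(1)=c$ if $k\in\mc K\setminus\{0\}$.
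\end{lemma}

\begin{proof}
Let $n$ be the least integer with $n\ge\max\{k,3\}$. Take nonnegative bumps $f_3,\dots,f_n$ supported in disjoint subintervals of $(0,1)$, and set $F=\varkappa\sum s_if_i$. By \eqref{eq:rec}, $\varkappa^{-5}h_j(1)$ is a polynomial in $(s,\varkappa)$ of the form
\[ -\frac4j\binom j3\sum_is_i^5\int p^{j-3}f_i^5\,dp+O(\varkappa^4),\qquad3\le j\le n . \]
The determinant of the matrix $(\int p^{j-3}f_i^5)$ is an average of Vandermonde determinants of one sign, so it is nonzero. The same holds for every minor obtained by deleting the row $j=n$ and one column.

Hence, at $\varkappa=0$, the vector $(0,\dots,0,1)$ is attained at a point where all $s_i\ne0$. The derivative in $s$ is invertible there. The implicit function theorem gives the claim with $c=\varkappa^5$ and $\varkappa$ small.
\end{proof}

We now set
\[ G(q)=\begin{cases}0,&k\in\mc K,\\cq^{-k},&k\notin\mc K,\end{cases}\qquad\nu(t)=\begin{cases}\theta^{1/2}t^{-k-1/2},&k\ne0,\\t^{-3/2},&k=0.\end{cases} \]
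Fix $\iota\in(0,\frac1{10}]$ such that $6\iota<4k+2$ and $(k,k+\iota)$ contains no integer. Note that $\iota-k<\frac12$.

\begin{lemma}\label{lem:ext}
Let $F$ be continuous on $[0,P]$, $P\ge T/2$, and equal to $F_\xi$ on $[0,T/4]$, where $|\xi_j|\le2\theta T^{j-k}$. Suppose that
\[ |F(p)|\le p^{\iota-k}\quad(T/4\le p\le P),\qquad|h_j(p)|\le\theta p^{j-k}\quad(j\in\mc J,\ T\le p\le P). \]
Then, for $3\le j\le k$ and $1\le p\le P$,
\begin{equation}\label{eq:hj}
|h_j'(p)|\lesssim\max\{p,T\}^{j-k-1-\iota}.
\end{equation}
Consider the solution of \eqref{eq:V} for $t\ge T$, $p\le P$ and $r\ge\rho/4$. There $w_q$ and $w_p-F'$ are $o(1)$ in $L^2(dr)$. Where in addition $r\le2\rho$, we have for $k\ne0$
\begin{equation}\label{eq:ext}
|w-F-cq^{-k}|+t\big(|w_q+kcq^{-k-1}|+|w_p-F'|+|w|^5r^{-3}\big)\lesssim\theta t^{-k},
\end{equation}
and for $k=0$
\begin{equation}\label{eq:ext0}
|w-F|+t\big(|w_q|+|w_p-F'|+|w|^5r^{-3}\big)\lesssim_\theta t^{-3/2}.
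\end{equation}
In particular, \eqref{eq:Z} holds with $C\nu$ in place of $\nu$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:comp} applies, uniformly in $T$, with $\sigma=k$ and $A(p)=C(1+p)^{\max\{\iota-k,0\}}$. It gives \eqref{eq:ext0}. It also gives $|w_q|+|w_p-F'|\lesssim_\theta A(q)^5q^{-3}+q^{-k-1}$, which implies the $L^2$ claim.

Let $p\ge1$ and $\bar p=\max\{p,T\}$. If $|h_i(p)|\lesssim\bar p^{\,i-k+\iota}$ for all $0\le i<j$, then \eqref{eq:rec} gives
\[ |h_j'(p)|\lesssim\bar p^{\,j-3-5k+5\iota}\le\bar p^{\,j-k-1-\iota}. \]
For $i=0$ the premise holds by assumption, since $F=0$ on $[1,T/4]$. For $i\ge3$ it holds by assumption when $p\ge T$, and it follows inductively by integration from $p=1$ when $p\le T$. This proves \eqref{eq:hj}. Consequently $|h_j(p)|\lesssim\theta\bar p^{\,j-k}$ for $j\in\mc J$, and $h_k=c+o(1)$ if $k\in\mc K\setminus\{0\}$.

Let $H_+(p)=\sum_{j\ge3,\,j>k}|h_j(p)|\tilde p^{-j}$. For $p\ge p_0(\theta)$, Lemma \ref{lem:comp} gives $H_+\le A$. Hence $X(p,\tilde p)^5\lesssim p^{5\iota-5k}+A^4H_+$. All indices in $H_+$ are at least $k+\iota$, so \eqref{eq:maj} yields
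\[ p^{k+\iota}H_+(p)\lesssim_\theta1+\int_{p_0}^p\big(s^{6\iota-4k-3}+s^{-3}A(s)^4\,s^{k+\iota}H_+(s)\big)\,ds . \]
Both $s^{6\iota-4k-3}$ and $s^{-3}A^4$ are integrable. By Gronwall's inequality,
\begin{equation}\label{eq:Hplus}
H_+(p)\lesssim_\theta p^{-k-\iota}.
\end{equation}
For $\rho/4\le r\le2\rho$ it follows that $|h_p|+|w|^5r^{-3}\lesssim_\theta t^{5\iota-5k-3}\le t^{-k-1-\iota}$. Since $q-\tilde p\ge\rho/4$, the remaining bounds in \eqref{eq:ext} follow from \eqref{eq:dq} and Lemma \ref{lem:comp}.
\end{proof}

\subsection{The initial data}
The parameters are $z=(z_+,z_0,(z_j)_{j\in\mc J})$, each ranging over $[-2,2]$. If $k\le0$ we drop $z_0$ from the list and set it equal to $0$. Let $\chi$ be a smooth cutoff with $\chi=0$ on $(-\infty,\frac14]$ and $\chi=1$ on $[\frac12,\infty)$. For $p\le T$ define
\[ F^0(p)=F_\xi(p)+c_*T^{-k}\chi(p/T),\qquad\xi_j=\theta T^{j-k}z_j,\qquad c_*=\begin{cases}c(1+z_0/2),&k\ne0,\\2c,&k=0.\end{cases} \]
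Let $w^0$ be the smooth solution of \eqref{eq:V} given by Lemma \ref{lem:comp}, including the region $p\le0$. By Lemma \ref{lem:ext},
\[ a_0:=w^0(T,\theta T)=2cT^{-k}\big(1+z_0/4+O(\theta)\big). \]
With $\ell_0=a_0^2/\sqrt3$, we prescribe at $t=T$
\begin{align*}
w&=\chi(r/\rho)w^0+(1-\chi(r/\rho))Q_{a_0},\\
w_t&=\chi(r/\rho)w^0_t+z_+\nu(T)\ell_0^{-1/2}\zeta(r/\ell_0).
\end{align*}
These data are smooth on $\R^3$ and depend continuously on $z$ in the energy space. The solution agrees with $w^0$ for $p\le(1-\frac\theta2)T$. Therefore, for $p\le0$,
\begin{equation}\label{eq:supp}
w=0\quad\text{if }k\in\mc K,\qquad|w|+q|\nabla w|\lesssim q^{-k}\quad\text{if }k\notin\mc K .
\end{equation}

The orthogonality condition holds with $a(T)=a_0$. At $t=T$ and for $\rho/4\le r\le\rho$, the function $F^0(p)$ is constant. Thus $|w^0_r|+|w^0_t|+Q_{a_0}'\lesssim\rho^{-1/2}\nu$ and $|w^0-Q_{a_0}|\lesssim\rho^{1/2}\nu$ there. It follows that $d(T)\lesssim\nu(T)$. By Lemma \ref{lem:ext}, the global distance
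\[ D(t):=\|(w_r-Q_a',w_t)\|_{L^2(0,\infty)} \]
satisfies $D(T)\le2\delta_1$.

Suppose that the solution carries a bubble with $D\le3\delta_1$ and $d=o(1)$ up to a time $t$. Then its data in $r\ge\rho/4$ are small. By the small data theory and finite speed of propagation, it extends to all later times in the region $p\le(1-\frac\theta4)t$. For times before $T$ and $p\le(1-\frac\theta2)T$ we extend it by $w^0$. In this way $F^0|_{[0,(1-\theta/2)T]}$ is continued to a function $F$, and \eqref{eq:V} holds for $r\ge\rho/2$ up to time $t$. Both $F$ and the $h_j$ depend continuously on $z$.

\subsection{The bootstrap}
With $\psi_\ell=\ell^{-1/2}\psi(\cdot/\ell)$, define
\[ y_\pm=\int_0^\infty\big(w_t\pm\gamma\ell^{-1}\eps\big)\psi_\ell\,dr \]
and
\[ Y_+=\frac{y_+}\nu,\qquad Y_0=4\Big(\frac{t^kb}{2c}-1\Big),\qquad Y_j=\theta^{-1}t^{k-j}h_j(t-\rho/2)\quad(j\in\mc J). \]
Let $Y$ be the vector of those components which correspond to the parameters $z$.

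The region $r\ge\rho/4$ contributes only $O((\ell/\rho)^5)=O(d^2)$ to $y_\pm$, because $\psi$ decays exponentially. Hence $y_\pm(T)=(z_++o(1))\nu(T)$. Together with \eqref{eq:ba} and \eqref{eq:hj}, this gives
\begin{equation}\label{eq:YT}
Y(T)=z+O(\theta),\qquad\text{and }Y_0(T)=O(\theta)\text{ if }k\le0 .
\end{equation}

\begin{proposition}\label{prop:boot}
Suppose that on $[T,t_1]$ the solution carries a bubble, that $|Y|_\infty\le1$, and that
\begin{equation}\label{eq:boot}
D\le3\delta_1,\quad d\le\nu^{2/3},\quad|F(p)|\le p^{\iota-k}\ \ (T/4\le p\le t-\rho/2),\quad|Y_0|\le1\ \text{ if }k\le0 .
\end{equation}
Then $d\lesssim\nu$, $a\simeq t^{-k}$, and all inequalities in \eqref{eq:boot} are strict. Moreover, $Y_iY_i'>0$ whenever a component $Y_i$ of $Y$ has modulus $1$.
\end{proposition}

\begin{proof}
(1) \emph{The hyperbolic modes.} We differentiate $y_\pm$, using $\int\phi\psi_\ell=0$ and the bound $|\ell'|\lesssim d$ from \eqref{eq:m}. On $(0,\rho)$ the nonlinear terms contribute at most $Cd^2\int r^{-3/2}\psi_\ell\,dr\lesssim d^2/\ell$. The region $r>\rho$ is negligible as before. Thus
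\[ \ell y_\pm'=\pm\gamma y_\pm+O(d^2). \]
Since $d^2=o(\nu)$ and $\ell/t=o(1)$, we get
\[ \ell(y_\pm/\nu)'=(\pm\gamma+o(1))\,y_\pm/\nu+o(1). \]
This proves the claim for $Y_+$, and it shows that $|y_-|\le3\nu$.

(2) \emph{The energy.} Lemma \ref{lem:ext} applies with $P=(1-\frac\theta2)t_1$. So Proposition \ref{prop:flux} gives $\mc E\le C\nu^2$. By \eqref{eq:coer},
\[ d^2\lesssim\mc E+C(y_+-y_-)^2\lesssim\nu^2 . \]
Hence $\rho^{1/2}d\lesssim\theta t^{-k}$. As $|Y_0|\le1$, the bound \eqref{eq:ba} gives $a\simeq t^{-k}$.

(3) \emph{The radiation.} We have $|w(t,\rho/2)|\le a+\rho^{1/2}d\lesssim t^{-k}$. By Lemma \ref{lem:ext}, $|F(t-\rho/2)|\lesssim t^{-k}$, which improves the bound on $F$. By \eqref{eq:Ep}, the $L^2$ norm of $F'$ on $[(1-\theta)T,t-\rho]$ is $o(1)$. Lemma \ref{lem:ext} now gives $D\le\sqrt2\,\delta_1+o(1)$.

(4) \emph{The scale and the coefficients.} We have $\rho^{1/2}\alpha\lesssim t^{-k}$, and $m\lesssim t^k\nu$ by \eqref{eq:m}. For $k\ne0$, the right-hand side of \eqref{eq:b} is therefore at most
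\[ C_\theta t^{-5k-3}+Ct^k\nu^2\lesssim\theta t^{-k-1}. \]
By \eqref{eq:ext}, $b'=(-2kc+O(\theta))t^{-k-1}$. Together with \eqref{eq:hj}, this gives
\[ tY_0'=kY_0+O(\theta),\qquad tY_j'=(k-j)Y_j+o(1). \]
For $k>0$ these are the remaining outgoing conditions. For $k<0$ the first equation and \eqref{eq:YT} keep $Y_0=O(\theta)$. For $k=0$, \eqref{eq:b} and \eqref{eq:ext0} give $b'=O_\theta(t^{-5/2})$, so again $Y_0=O(\theta)$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:ex}}
Let $t_*(z)$ be the supremum of the times $t_1$ for which the hypotheses of Proposition \ref{prop:boot} hold. If $|Y(T)|_\infty>1$, set $t_*=T$.

Suppose that $t_*$ is finite for every $z$. Up to time $t_*$ we have $a\simeq t^{-k}$ and $D\le3\delta_1$, so $u[t]$ stays in a small neighborhood of a compact set. The solution therefore continues past $t_*$, and Proposition \ref{prop:boot} shows that $|Y(t_*)|_\infty\ge1$. The exit is transversal, so $t_*$ is continuous in $z$.

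Thus $z\mapsto Y(t_*(z))$ is a continuous map on the cube without zeros. On the boundary of the cube we have $t_*=T$ by \eqref{eq:YT}, and there the map is within $O(\theta)$ of the identity. This contradicts Brouwer's theorem. Hence $t_*(z)=\infty$ for some $z$.

The corresponding solution is smooth and global, with $d\to0$ and $\ell/t\to0$. So it eventually carries a bubble of every smaller aperture. If $k=0$, then $b'$ is integrable, and $a$ has a positive limit.

Let $k\ne0$. For $j\in\mc J$ we have $h_j\to0$, so \eqref{eq:hj} gives $h_j=O(p^{j-k-\iota})$. If $k\in\mc K$, then $h_k$ has a positive limit. The proof of \eqref{eq:Hplus} works for every smaller aperture and large $p$. Repeating the end of the proof of Lemma \ref{lem:ext} with this information verifies the hypotheses of Corollary \ref{cor:rate}, with $c$ replaced by $\lim h_k$ if $k\in\mc K$.

In all cases, therefore, $3/a^2\sim\Lambda t^\mu$ with $\Lambda>0$. The rescaling $u\mapsto s^{1/2}u(st,sx)$ multiplies $\Lambda$ by $s^{1+\mu}$. It preserves \eqref{eq:supp} and the bound on $D$. So we may assume $\Lambda=1$.

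We have $D\le3\delta_1$ and
\[ \|\partial_tW_{t^\mu}\|_{L^2(B_t)}+\|\nabla W_{t^\mu}\|_{L^2(\R^3\setminus B_t)}\lesssim t^{-(1+\mu)/2}. \]
Hence \eqref{eq:DK} holds for large $t_0$. The free wave $v$ is provided by Theorem \ref{thm:rig}. The support and decay properties are contained in \eqref{eq:supp}.

It remains to prove the optimality in (2). Let $\mu\notin\mc S$, and let $u$ be any radial solution which satisfies \eqref{eq:DK} with $\delta$ small. Then $\|u(t)-W_{t^\mu}\|_{L^6}\lesssim\delta$ for large $t$. Free waves tend to zero in $L^6$. So $u$ does not scatter, and its scale satisfies $\lambda(t)\simeq t^\mu$. By Theorem \ref{thm:rig}, the data cannot have a decay order $\sigma>\mu/2$.\qed

\begin{thebibliography}{99}
\bibitem{CHS} X.~Chen, J.~Holmer, S.~Shen, \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.
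\bibitem{CMM} R.~C\^ote, Y.~Martel, F.~Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. 27 (2011).
\bibitem{PMW} M.~del Pino, M.~Musso, J.~Wei, \emph{Infinite-time blow-up for the 3-dimensional energy-critical heat equation}, Anal. PDE 13 (2020).
\bibitem{DK} R.~Donninger, J.~Krieger, \emph{Nonscattering solutions and blowup at infinity for the critical wave equation}, Math. Ann. 357 (2013).
\bibitem{DKM} T.~Duyckaerts, C.~Kenig, F.~Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. 1 (2013).
\bibitem{FK} M.~Fila, J.~R.~King, \emph{Grow up and slow decay in the critical Sobolev case}, Netw. Heterog. Media 7 (2012).
\bibitem{JL} J.~Jendrej, A.~Lawrie, \emph{Two-bubble dynamics for threshold solutions to the wave maps equation}, Invent. Math. 213 (2018).
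\bibitem{Kad} I.~Kadar, \emph{Smooth finite time singularity formation without quantization}, arXiv:2603.14985.
\bibitem{KNS} J.~Krieger, K.~Nakanishi, W.~Schlag, \emph{Center-stable manifold of the ground state in the energy space for the critical wave equation}, Math. Ann. 361 (2015).
\bibitem{KST} J.~Krieger, W.~Schlag, D.~Tataru, \emph{Slow blow-up solutions for the $H^1(\R^3)$ critical focusing semilinear wave equation}, Duke Math. J. 147 (2009).
\bibitem{LX} S.~Looi, H.~Xiong, \emph{Asymptotic expansions for semilinear waves on asymptotically flat spacetimes}, arXiv:2407.08997.
\bibitem{Pil} M.~Pillai, \emph{Global, non-scattering solutions to the quintic, focusing semilinear wave equation on $\R^{1+3}$}, arXiv:2108.12024.
\bibitem{Shen} R.~Shen, \emph{Nonexistence of multi-bubble radial solutions to the 3D energy critical wave equation}, arXiv:2603.21602.
\bibitem{Sog} C.~D.~Sogge, \emph{Lectures on non-linear wave equations}, 2nd ed., International Press, 2008.
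\bibitem{SBCR} N.~Szpak, P.~Bizo\'n, T.~Chmaj, A.~Rostworowski, \emph{Linear and nonlinear tails II: exact decay rates in spherical symmetry}, arXiv:0712.0493.
\end{thebibliography}

\end{document}
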